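# Diameter two renormings and the Radon–Nikodým property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a real Banach space fails the Radon–Nikodým property if and only if it has an equivalent norm for which every slice of the unit ball has diameter 2. Likewise, it can be renormed with the diameter two property if and only if it fails the convex point of continuity property, and with the strong diameter two property if and only if it is not strongly regular. No separability is assumed. We also show that every Banach space containing $\ell_1$ has an equivalent norm with octahedral bidual, answering a 1989 question of Godefroy. Finally, we construct a space with the symmetric strong diameter two property that does not contain $c_0$.

## 1. Introduction

All Banach spaces are real. A *slice* of a nonempty bounded convex set $C\subset X$ is a set
$$S(C,f,\alpha)=\{x\in C: f(x)>\sup f(C)-\alpha\},\qquad f\in X^*,\ \alpha>0.$$
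Consider three classes of subsets of $C$:

1. slices;
2. nonempty relatively weakly open subsets;
3. convex combinations $\sum_{i=1}^k\lambda_iS_i$ of slices.

The space $X$ has the *Radon–Nikodým property* (RNP), has the *convex point of continuity property* (CPCP), or is *strongly regular*, if every nonempty bounded closed convex set has subsets of arbitrarily small diameter in class 1, 2 or 3, respectively (see [7, 8]). These properties are isomorphic invariants.

At the other extreme, $X$ has the *slice-D2P*, the *D2P* or the *SD2P* if all subsets of $B_X$ in class 1, 2 or 3, respectively, have diameter 2. It has the *symmetric strong diameter two property* (SSD2P) if, for all slices $S_1,\dots,S_k$ of $B_X$ and $\varepsilon>0$, there are $x_i\in S_i$ and $y\in B_X$ with $\|y\|>1-\varepsilon$ and $x_i\pm y\in S_i$ for all $i$.

A space $Y$ is *octahedral* if for all $y_1,\dots,y_k\in S_Y$ and $\varepsilon>0$ there is $y\in S_Y$ with $\|y_i+y\|>2-\varepsilon$ for all $i$. A space has the SD2P if and only if its dual is octahedral [2].

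The diameter two properties depend delicately on the norm. For example, Haller, Kaasik and Ostrak [11] showed that all four differ from their weak-star versions even in spaces of Lipschitz functions, and that an octahedral Lipschitz-free space need not have octahedral bidual. The basic isomorphic problem is to decide which spaces can be *renormed* to have these properties.

### Previous results

**Slices.** Schachermayer, Sersouri and Werner [18] proved that a space failing the RNP can be renormed so that all slices of the ball have diameter at least $1-\varepsilon$. They left open whether $2-\varepsilon$ is possible. E. Werner [19] obtained this for Banach lattices, and Ivakhno [13] obtained radius $1-\varepsilon$ in general. The problem of reaching diameter exactly 2 is recorded in [1]. In July 2026, López-Pérez and Rueda Zoca [15] listed as open both the weaker problem of reaching radius 1 and the existence of any space with the CPCP and the slice-D2P.

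**Weakly open sets.** The paper [15] constructs strongly regular spaces in which all nonempty relatively weakly open subsets of the ball have diameter at least $2-\varepsilon$. It asks whether every space failing the CPCP can be renormed so that these sets have radius 1, and whether some strongly regular space has such a norm.

**Convex combinations of slices.** Whether every space that is not strongly regular has an SD2P renorming is Question 2 of [14]; see also [3]. Godefroy [10] proved that $X$ has an octahedral renorming exactly when it contains $\ell_1$, and asked whether the bidual can then be made octahedral. Langemets and López-Pérez [14] proved this for separable $X$.

**The SSD2P.** Every space containing $c_0$ has an SSD2P renorming [4]. Haller, Langemets, Lima and Nadel [12] asked whether every space with the SSD2P contains $c_0$.

### New results

**Theorem A.** *Let $X$ be a Banach space.*

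1. *$X$ has an equivalent norm with the slice-D2P if and only if it fails the RNP.*
2. *$X$ has an equivalent norm with the D2P if and only if it fails the CPCP.*
3. *$X$ has an equivalent norm with the SD2P if and only if it is not strongly regular.*

There are spaces with the point of continuity property, hence the CPCP, that fail the RNP [6]. There are also strongly regular spaces that fail the CPCP [9]. Thus Theorem A gives a space with the point of continuity property and the slice-D2P, and a strongly regular space with the D2P. Since a subset of the unit ball of diameter 2 has radius 1, it answers Questions 1–3 of [15].

**Theorem B.** *Every Banach space $X$ containing $\ell_1$ has an equivalent norm $|\cdot|$ and a sequence $(v_n)\subset X$ with $|v_n|=1$ such that*
$$\lim_n|x^{**}+v_n|=|x^{**}|+1\qquad\text{for every }x^{**}\in X^{**}.$$
*In particular, the bidual norm is octahedral and the dual norm has the SD2P.*

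**Theorem C.** *There is a separable Banach space with the SSD2P that contains no isomorphic copy of $c_0$.*

Parts 2 and 3 of Theorem A are proved in Section 3, and part 1 in Section 4. Sections 5 and 6 are independent of these.

## 2. Preliminaries

The "only if" parts of Theorem A are immediate: the new unit ball witnesses the failure of the isomorphic property.

For a bounded closed convex symmetric set $B$ with nonempty interior, $\|\cdot\|_B$ denotes the equivalent norm with unit ball $B$. Unless stated otherwise, distances refer to the original norm.

**Bourgain's lemma** [8, Lemma II.1]. *Every nonempty relatively weakly open subset of a bounded closed convex set $C$ contains a convex combination of slices of $C$.*

**Lemma 2.1.** *For every finite-dimensional subspace $F\subset X$ there is a finite set $\Phi_F\subset B_{X^*}$ such that*
$$\operatorname{dist}(u,F)\ge(\|u\|-2)/3\quad\text{whenever }|\varphi(u)|<1\text{ for all }\varphi\in\Phi_F.$$

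*Proof.* Choose $\Phi_F$ with $\|y\|\le2\max_{\varphi\in\Phi_F}|\varphi(y)|$ on $F$. For $u$ as above and $y\in F$ we get $\|y\|\le2\|u-y\|+2$. Hence $\|u\|\le3\|u-y\|+2$. ∎

## 3. The D2P and the SD2P

Say that a nonempty bounded convex set $K\subset X$ has property $(P_k)$ if the following holds.

> For all $x,y\in K^k$, every finite-dimensional subspace $F\subset X$ and every weak neighbourhood $W$ of $0$, there are $g\in B_{X^*}\cap F^\perp$ and $u,v\in W^k$ such that $x+u,\ y+v\in K^k$ and $g(u_i)=1$, $g(v_i)=-1$ for all $i\le k$.

**Lemma 3.1.** *If $X$ fails the CPCP, it contains a symmetric set with $(P_1)$. If $X$ is not strongly regular, it contains a symmetric set with $(P_k)$ for all $k$.*

*Proof.* In the first case let $k=1$, and in the second let $k$ be arbitrary. After scaling, and using Bourgain's lemma in the second case, we obtain a bounded closed convex set $C$, independent of $k$, such that every convex combination of $k$ nonempty relatively weakly open subsets of $C$ has diameter greater than 16. Let $R=\operatorname{diam}C$. We may take all neighbourhoods $W$ open and convex.

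*Step 1. Given $x\in C^k$, a probability vector $\lambda$, $F$ and $W$, there are $g\in B_{X^*}\cap F^\perp$ and $u\in W^k$ with $x+u\in C^k$ and $\sum_i\lambda_ig(u_i)\ge2$.*

Shrink $W$ so that $|\varphi|<1$ on $W$ for $\varphi\in\Phi_F$. The set $\sum_i\lambda_i(C\cap(x_i+W))$ has diameter greater than 16. So there is $u\in W^k$ with $x+u\in C^k$ and $\|\sum_i\lambda_iu_i\|>8$. Apply Lemma 2.1 and the Hahn–Banach theorem.

*Step 2. Given $x\in C^k$, $F$ and $W$, there are $g\in B_{X^*}\cap F^\perp$ and $u\in W^k$ with $x+u\in C^k$ and $g(u_i)\ge1$ for every $i$.*

We use Blackwell's approachability argument [5]. Fix a large integer $L$. We choose $g_j\in B_{X^*}$ and $u^j\in(W/L)^k$ for $j=1,\dots,L$, keeping track of the vectors $d^j\in\mathbb R^k$ given by
$$d^j_i=\sum_{l\le j}\bigl(2-g_l(u^l_i)\bigr),\qquad d^0=0.$$
At step $j$, apply Step 1 to $x+u^1+\dots+u^{j-1}$, with $\lambda$ proportional to the positive part $d^{j-1}_+$. If this part is zero, use any $\lambda$. By enlarging the subspace and shrinking the neighbourhood, arrange that:

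- $g_j$ vanishes on $F$ and on all $u_i^l$ with $l<j$;
- $|g_l(u_i^j)|\le1/(2L)$ for all $i$ and all $l<j$.

The choice of $\lambda$ gives $\langle d_+^{j-1},d^j-d^{j-1}\rangle\le0$. Hence, in the Euclidean norm,
$$|d^j_+|^2\le|d_+^{j-1}+d^j-d^{j-1}|^2\le|d_+^{j-1}|^2+k(R+2)^2.$$
Thus $d_i^L\le(R+2)\sqrt{kL}$. Put $g=L^{-1}\sum_jg_j$ and $u=\sum_ju^j$. Then
$$g(u_i)\ge2-(R+2)\sqrt{k/L}-\tfrac14\ge1$$
for large $L$.

*Step 3.* Let $x,y\in C^k$. Apply Step 2 to $x$, $F$ and $W/3$, obtaining $g',u'$. Apply it again to $y$, $F+\operatorname{span}\{u_i'\}$ and $(W/3)\cap\{|g'|<1\}$, obtaining $g'',v'$. Then $g=(g'-2g'')/3$ lies in $B_{X^*}\cap F^\perp$, and
$$g(3u'_i)\ge1,\qquad g(3v'_i)\le-1.$$
Multiplying each $u'_i$ and $v'_i$ by a number in $(0,1]$ gives equalities. So $3C$ has $(P_k)$. The symmetric set $K=3C-3C$ also has $(P_k)$, since we can perturb the first summand alone. ∎

The next lemma produces a finite family of perturbations, together with functionals that detect them. Condition (iii) says that a functional in the family can be close to 1 on a given perturbation only if it is close in norm to the functional attached to that perturbation. This is what lets us reach exactly 2 in an arbitrary, possibly nonseparable, space.

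**Lemma 3.2.** *Let $K$ have $(P_k)$. Let $x\in K^k$ and $n\in\mathbb N$, let $F$ be finite-dimensional, and let $W$ be a weak neighbourhood of $0$. There is a finite family $(h_c,u^c,v^c)_{c\in\Gamma}$, with $h_c\in B_{X^*}\cap F^\perp$ and $u^c,v^c\in W^k$, such that:*

*(i) $x+u^c,\ x+v^c\in K^k$ for all $c$.*

*(ii) For all $f_1,\dots,f_n\in B_{X^*}$ there is $c\in\Gamma$ with $|f_l(u_i^c)|,|f_l(v_i^c)|<1/n$ for all $l,i$.*

*(iii) For all $b,c\in\Gamma$ there is $\rho\in[0,1]$, equal to $1$ if $b=c$, such that for all $i$,*
$$\|h_b-h_c\|\le2(1-\rho),\qquad|h_b(u^c_i)-\rho|\le\tfrac1n,\qquad|h_b(v_i^c)+\rho|\le\tfrac1n.$$

*Proof.* Assume $W$ is convex. Let $R=\operatorname{diam}K$ and fix an integer $L\ge n(R+1)$.

We build a finite tree all of whose leaves have height $L$. Each node $s$ carries points $x^s,y^s\in K^k$, both equal to $x$ at the root. Each other node $t$ also carries a triple $(g_t,\bar u^t,\bar v^t)$. Nodes of height less than $L$ are processed one at a time, level by level.

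When $s$ is processed, let $F_s$ be the span of $F$ and all vectors $\bar u_i^t,\bar v_i^t$ chosen so far. Let $W_s$ consist of those $w\in W/L$ with $|g_t(w)|<L^{-2}$ for all $g_t$ chosen so far.

For each $(f_1,\dots,f_n)\in(B_{X^*})^n$, property $(P_k)$ supplies a triple $(g,\bar u,\bar v)$ for the data $x^s,y^s,F_s,W_s$ that also satisfies
$$|f_l(\bar u_i)|,\ |f_l(\bar v_i)|<\frac1{nL}\qquad\text{for all }l,i.\tag{3.1}$$
For a fixed triple, (3.1) is a weak-star open condition on $(f_1,\dots,f_n)$. By compactness, finitely many triples suffice for all of $(B_{X^*})^n$. Let these label the children $t$ of $s$, and put $x^t=x^s+\bar u^t$ and $y^t=y^s+\bar v^t$.

By construction,
$$|g_t(\bar u_i^{t'})|,\ |g_t(\bar v_i^{t'})|\le L^{-2}\quad\text{if $t,t'$ have different parents}.\tag{3.2}$$

Let $\Gamma$ be the set of leaves. If $c_1,\dots,c_L=c$ is the path to a leaf $c$, with the root omitted, set
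$$h_c=\frac1L\sum_{j=1}^Lg_{c_j},\qquad u^c=\sum_{j=1}^L\bar u^{c_j},\qquad v^c=\sum_{j=1}^L\bar v^{c_j}.$$
Then (i) holds. For (ii), descend the tree, always choosing a child that satisfies (3.1).

For (iii), suppose that $b_j=c_j$ exactly for $j\le m$, and let $\rho=m/L$. The bound on $\|h_b-h_c\|$ is clear. In the sum
$$h_b(u_i^c)=\frac1L\sum_{j,l}g_{b_j}(\bar u_i^{c_l}),$$
the terms with $j=l\le m$ equal 1. The term with $j=l=m+1$, if present, has modulus at most $R$. All other terms are covered by (3.2). Therefore $|h_b(u^c_i)-\rho|\le(R+1)/L\le1/n$. The estimate for $v_i^c$ is the same. ∎

### Proof of Theorem A, parts 2 and 3

Let $I=\{1\}$ for part 2 and $I=\mathbb N$ for part 3. By Lemma 3.1 there is a symmetric set $K$ with $(P_k)$ for all $k\in I$.

**The norm.** We construct countable sets $\{0\}=D_0\subset D_1\subset\dots\subset K$ and seminorms $p_n\le\|\cdot\|$.

At stage $n$, select $k\in I$ and a tuple $x\in D_{n-1}^k$. Apply Lemma 3.2 with this $x$ and $n$, where:

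- $F$ is spanned by the entries of $x$ and all vectors $u_i^c,v_i^c$ from earlier stages;
- $W=\{w:p_m(w)<1/n\text{ for all }m<n\}$.

Call the resulting index set $\Gamma_n$, and put $p_n(w)=\max_{c\in\Gamma_n}|h_c(w)|$. Each $p_n$ is weakly continuous, so the sets $W$ are weak neighbourhoods of $0$. Let $D_n$ be the rational absolutely convex hull of $D_{n-1}$ and all the points $x_i+u^c_i$ and $x_i+v_i^c$.

Let $D=\bigcup_nD_n$. We arrange that each tuple in $D^k$, $k\in I$, is selected infinitely often. For example, the stages $2^m(2j-1)$, $j\in\mathbb N$, can list the tuples from $D_m$ with infinite repetition.

Put $p=\sup_np_n$ and
$$B=\overline{\bigl(\operatorname{conv}D+\tfrac18B_X\bigr)\cap\{p\le\tfrac12\}}.$$
This set is bounded, closed, convex and symmetric, and it contains $\frac18B_X$. Moreover $\|\cdot\|_B\ge2p$. Multiplying by scalars slightly less than 1 and approximating by points of $D$ shows that
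$$A=\{x+z:x\in D,\ \|z\|\le\tfrac18,\ p(x+z)<\tfrac12\}$$
is norm dense in $B$.

**The diameter.** Let $k\in I$, and let $U_1,\dots,U_k$ be nonempty relatively weakly open subsets of $B$. Choose $w_i=x_i+z_i\in U_i\cap A$, written as in the definition of $A$. There are $f_1,\dots,f_r\in B_{X^*}$ and $\gamma>0$ such that $U_i$ contains every $w\in B$ with $\max_l|f_l(w-w_i)|<\gamma$.

Take a stage $n\ge\max\{8,r,1/\gamma\}$ at which $(x_1,\dots,x_k)$ is selected, and so large that $p(w_i)+1/n\le1/2$ for all $i$. Choose $c\in\Gamma_n$ by Lemma 3.2(ii) for $f_1,\dots,f_r$. Define
$$s_i=\tfrac12-\tfrac1n-h_c(z_i),\qquad t_i=\tfrac12-\tfrac1n+h_c(z_i),$$
$$w_i^+=w_i+s_iu_i^c,\qquad w_i^-=w_i+t_iv_i^c.$$
Since $s_i,t_i\in[\frac14,1]$, both $w_i^\pm$ lie in $\operatorname{conv}D+\frac18B_X$. We check that $p_m(w_i^\pm)\le\frac12$ for every $m$.

For $m<n$, we have $p_m(w_i^\pm)\le p(w_i)+1/n\le\frac12$. For $m>n$, the seminorm $p_m$ vanishes on $u_i^c$ and $v_i^c$, so $p_m(w_i^\pm)=p_m(w_i)$.

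For $m=n$, let $b\in\Gamma_n$. Using $h_b(x_i)=0$, Lemma 3.2(iii) and $s_i\ge\frac14$, we get
$$h_b(w_i^+)\le h_c(z_i)+\frac{1-\rho}4+s_i\rho+\frac1n\le h_c(z_i)+s_i+\frac1n=\frac12.$$
Also $h_b(w_i^+)\ge-\frac18-\frac1n\ge-\frac12$. In the same way,
$$\frac18+\frac1n\ge h_b(w_i^-)\ge h_c(z_i)-\frac{1-\rho}4-t_i\rho-\frac1n\ge-\frac12.$$

Thus $w_i^\pm\in B$, and the choice of $c$ gives $w_i^\pm\in U_i$. Taking $b=c$ in (iii) yields
$$h_c(w_i^+)\ge\tfrac12-\tfrac2n,\qquad h_c(w_i^-)\le-\tfrac12+\tfrac2n.$$
For every probability vector $\lambda$, therefore,
$$\Bigl\|\sum_i\lambda_iw_i^+-\sum_i\lambda_iw_i^-\Bigr\|_B\ge2-\frac8n.$$
Since $n$ can be arbitrarily large, $\sum_i\lambda_iU_i$ has diameter 2 for $\|\cdot\|_B$. ∎

## 4. The slice-D2P

Suppose that $X$ fails the RNP. If $X$ is not strongly regular, part 3 of Theorem A gives a norm with the SD2P, hence with the slice-D2P. So **assume in this section that $X$ is strongly regular**.

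Fix a bounded closed convex set $C$ all of whose slices have diameter greater than 20. Until the last step of the proof, "slice" means slice of $C$ unless another set is named. Write $\operatorname{osc}(g,S)=\sup g(S)-\inf g(S)$.

We shall build a bush from small combinations of slices. This idea goes back to Bourgain and to Schachermayer's work on the Krein–Milman property [17].

**Lemma 4.1.** *Let $S$ be a slice and let $\varepsilon>0$.*

*(a) There are slices $S_1,\dots,S_m\subset S$ with $\operatorname{diam}(\frac1m\sum_aS_a)<\varepsilon$. For any such slices and any $g\in B_{X^*}$, some $a$ satisfies $\operatorname{osc}(g,S_a)<\varepsilon$.*

*(b) For every finite-dimensional $F$ there are $g\in B_{X^*}\cap F^\perp$ and a slice $S'\subset S$ on which $g>2$.*

*Proof.* (a) Write $S=S(C,f,\alpha)$ and $\sigma=\sup f(C)$. By strong regularity, the set
$$C'=\{x\in C:f(x)\ge\sigma-\alpha/4\}$$
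has a convex combination of slices of diameter less than $\varepsilon/2$. Since $S(C,f,\alpha/4)$ is dense in $C'$, each slice of $C'$ contains a nonempty relatively weakly open subset of $C$. Bourgain's lemma therefore gives a convex combination $\sum_j\lambda_jV_j\subset C'$ of slices of $C$, of diameter less than $\varepsilon/2$.

We have $\sum_j\lambda_j(\sigma-\inf f(V_j))\le\alpha/4$. Hence the $V_j$ not contained in $S$ have total weight at most $1/4$. Discard them and normalize the remaining weights. The diameter is then less than $2\varepsilon/3$. Approximating the weights by rationals and repeating slices gives equal weights.

The last assertion follows from $\operatorname{osc}(g,\frac1m\sum_aS_a)=\frac1m\sum_a\operatorname{osc}(g,S_a)$.

(b) By repeated use of (a), we may shrink $S=S(C,f,\alpha)$ so that $\operatorname{osc}(\varphi,S)<1$ for all $\varphi\in\Phi_F$. Put $\sigma=\sup f(C)$, $M=\sup_{x\in C}\|x\|$ and $\tau=\alpha/(M+1)$.

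The slice $S(C,f,\tau)\subset S$ contains two points at distance greater than 20. By Lemma 2.1, their difference has distance at least 6 from $F$. So one of them, say $x$, satisfies $g(x)\ge3$ for some $g\in B_{X^*}\cap F^\perp$. The set
$$S'=\{y\in C:f(y)+\tau g(y)>\sigma+2\tau\}$$
contains $x$, and so it is a slice. For $y\in S'$ we have $g(y)>2$ and $f(y)>\sigma-\tau M>\sigma-\alpha$. ∎

**Lemma 4.2.** *Given slices $S_1,\dots,S_q$, not necessarily distinct, and $\varepsilon>0$, there are slices $S'_j\subset S_j$ and $g_1,\dots,g_q\in B_{X^*}$ such that $|g_i-\delta_{ij}|<\varepsilon$ on $S'_j$ for all $i,j$.*

*Proof.* The estimates persist when slices are shrunk, so it suffices to construct one $g_i$ at a time.

For every $j\ne i$, choose slices $S_{j,a}\subset S_j$ as in Lemma 4.1(a), and choose a point in each. Let $F$ be the span of these points. By (b) and then (a), there are $g\in B_{X^*}\cap F^\perp$ and a slice $S_i'\subset S_i$ with $g>2$ on $S'_i$ and $\operatorname{osc}(g,S_i')<\varepsilon$.

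For $j\ne i$, take $S'_j=S_{j,a}$ with $\operatorname{osc}(g,S_{j,a})<\varepsilon$. Since $g$ vanishes at a point of this slice, $|g|<\varepsilon$ on it. Finally, let $g_i=g/g(x)$ for any $x\in S_i'$. ∎

### Proof of Theorem A, part 1

**The bush.** Let $\varepsilon_n=2^{-n-6}$ and $N_n=1+1/\varepsilon_{n+1}$ for $n\ge0$. We construct finite sets $T_n$, slices $S_t$ and points $x_t\in S_t$ for $t\in T_n$. The set $T_0$ has two elements, and $S_t=C$ for both.

Given $T_n$ and its slices, use Lemma 4.1(a) to choose slices $S_{t,a}\subset S_t$, $1\le a\le m_n$, whose average has diameter less than $\varepsilon_n$. By repeating slices, we may use the same $m_n$ for all $t\in T_n$. Choose
$$x_t\in\frac1{m_n}\sum_aS_{t,a}\subset S_t.$$

Put $T_{n+1}=T_n\times\{1,\dots,m_n\}\times\{1,\dots,N_n\}$. Apply Lemma 4.2 to the list containing $N_n$ copies of each $S_{t,a}$. This gives slices $S_{(t,a,i)}\subset S_{t,a}$ and functionals $g_s\in B_{X^*}$, $s\in T_{n+1}$, such that
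$$|g_s-\delta_{ss'}|<\varepsilon_{n+1}\quad\text{on }S_{s'}\qquad(s,s'\in T_{n+1}).\tag{4.1}$$
Once the points at the next level have been chosen, we have, for $t\in T_n$ and **every** choice of indices $i(a)$,
$$\Bigl\|x_t-\frac1{m_n}\sum_ax_{(t,a,i(a))}\Bigr\|<\varepsilon_n.\tag{4.2}$$

Let $H_{n+1}$ consist of the functionals
$$h_{t,r,a,i,j}=\tfrac12\bigl(g_{(t,a,i)}+g_{(r,a,i)}-g_{(t,a,j)}-g_{(r,a,j)}\bigr),$$
where $t\ne r$ in $T_n$, $a\le m_n$, and $i\ne j$ in $\{1,\dots,N_n\}$. They have norm at most 2.

Call a triple $(z,t,r)$ *admissible at level $n$* if $\|z\|\le\frac14$, the nodes $t,r\in T_n$ are distinct, and
$$|h(z+y-y')|\le1+5\varepsilon_l\tag{4.3}$$
for all $1\le l\le n$, $h\in H_l$, $y\in S_t$ and $y'\in S_r$. Put
$$P_n=\{z+x_t-x_r:(z,t,r)\text{ is admissible at level }n\}.$$
These sets are uniformly bounded. They are symmetric, because $(-z,r,t)$ is admissible whenever $(z,t,r)$ is. Condition (4.3) is empty at level 0, so $\operatorname{conv}P_0\supset\frac14B_X$.

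**Claim.** *For every $w\in P_n$ there are $w_a^\pm\in P_{n+1}$ and $h_a\in H_{n+1}$, $a\le m_n$, such that*
$$\Bigl\|w-\frac1{m_n}\sum_aw_a^\pm\Bigr\|\le2\varepsilon_n,\qquad h_a(w_a^+-w_a^-)\ge2-8\varepsilon_{n+1}.\tag{4.4}$$

*Proof of the claim.* Write $w=z+x_t-x_r$ with $(z,t,r)$ admissible, and fix $a$. The $N_n$ numbers $\frac12(g_{(t,a,i)}+g_{(r,a,i)})(z)$ lie in $[-\frac14,\frac14]$. Hence there are $i\ne j$ such that $h_a=h_{t,r,a,i,j}$ satisfies $|h_a(z)|\le\varepsilon_{n+1}$.

Let $s=(t,a,i)$ and $s'=(r,a,j)$. We show that $(z,s,s')$ is admissible at level $n+1$. For $l\le n$, condition (4.3) is inherited, since the slices are nested.

Let $h\in H_{n+1}$, $y\in S_s$ and $y'\in S_{s'}$. By (4.1), $h(y)$ is within $2\varepsilon_{n+1}$ of the coefficient of $g_s$ in the formula for $h$. The same holds for $h(y')$ and $g_{s'}$. There are two cases.

- If the formula does not involve both $g_s$ and $g_{s'}$, then $|h(y-y')|\le\frac12+4\varepsilon_{n+1}$ and $|h(z)|\le\frac12$.
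- If it involves both, then $h=\pm h_a$, because $t\ne r$ and $i\ne j$. In this case $|h(y-y')|\le1+4\varepsilon_{n+1}$ and $|h(z)|\le\varepsilon_{n+1}$.

In both cases (4.3) holds for $l=n+1$. The same argument applies with $i$ and $j$ exchanged. Thus the points
$$w_a^+=z+x_{(t,a,i)}-x_{(r,a,j)},\qquad w_a^-=z+x_{(t,a,j)}-x_{(r,a,i)}$$
belong to $P_{n+1}$. The two estimates in (4.4) follow from (4.2) and (4.1), respectively. This proves the claim.

**The norm.** Define
$$B=\{w\in X:\operatorname{dist}(w,\operatorname{conv}P_n)\to0\}.$$
This set is bounded, closed, convex and symmetric.

By (4.4), every point of $\operatorname{conv}P_n$ is within $2\varepsilon_n$ of a point of $\operatorname{conv}P_{n+1}$. Iteration gives a Cauchy sequence with limit in $B$. Hence
$$\operatorname{conv}P_n\subset B+4\varepsilon_nB_X.\tag{4.5}$$
Taking $n=0$ gives $\sup f(B)\ge(\frac14-\frac1{16})\|f\|$ for every $f\in X^*$. By separation, $B\supset\frac3{16}B_X$. So $B$ is the unit ball of an equivalent norm. By (4.3),
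$$|h|\le1+5\varepsilon_l\quad\text{on }B\qquad(h\in H_l).\tag{4.6}$$

**The diameter.** Let $f\in X^*$ and $\sigma=\sup f(B)$. By the definition of $B$, there are $w_n\in P_n$ with $\liminf f(w_n)\ge\sigma$. Apply the claim to $w_n$, and choose $a$ with
$$f(w_a^+)+f(w_a^-)\ge2f(w_n)-4\varepsilon_n\|f\|.$$
By (4.5), there are $b_n^\pm\in B$ within $4\varepsilon_{n+1}$ of $w_a^\pm$. Then $f(b_n^\pm)\le\sigma$ and $\liminf(f(b_n^+)+f(b_n^-))\ge2\sigma$. Consequently $f(b_n^\pm)\to\sigma$, and both points eventually lie in any given slice $S(B,f,\alpha)$.

Finally, (4.4), (4.6) and $\|h_a\|\le2$ give
$$\|b_n^+-b_n^-\|_B\ge\frac{2-24\varepsilon_{n+1}}{1+5\varepsilon_{n+1}}\longrightarrow2.$$
Every slice of $B$ therefore has diameter 2 for $\|\cdot\|_B$. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

The proof of the separable case in [14] uses Talagrand's set of mixtures of biased product measures [18, Theorem 4.6]. We also use biased signs. However, we work with all measures on a dual ball for which each sign has bounded bias given the previous signs. This is the condition defining the sources of Santha and Vazirani [16].

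Choose $(e_n)\subset X$ with $\sum|a_n|\le\|\sum a_ne_n\|$ for all finitely supported scalar sequences, and with $\Lambda=\sup\|e_n\|<\infty$. Let
$$\Omega=\{\omega\in3B_{X^*}:|\omega(e_n)|=1\text{ for all }n\}.$$
This set is weak-star compact. Put $r_n(\omega)=\omega(e_n)$. Let $\Sigma_n$ be the finite algebra of clopen sets generated by $r_1,\dots,r_n$, with $\Sigma_0$ trivial.

Let $\mathcal M$ be the set of Radon probability measures $\mu$ on $\Omega$ such that
$$\Bigl|\int_Ar_n\,d\mu\Bigr|\le\tfrac12\mu(A)\qquad\text{for all $n$ and all atoms $A$ of }\Sigma_{n-1}.\tag{5.1}$$
The set $\mathcal M$ is convex, weak-star compact and invariant under $\omega\mapsto-\omega$.

Write $\beta(\mu)\in X^*$ for the barycentre of $\mu$, so that $\beta(\mu)(x)=\int\omega(x)\,d\mu(\omega)$. Then $B=\beta(\mathcal M)$ is a symmetric, convex, weak-star compact subset of $3B_{X^*}$. By (5.1),
$$|x^*(e_n)|\le\tfrac12\qquad(x^*\in B,\ n\in\mathbb N).\tag{5.2}$$

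**The set $B$ contains a ball.** Let $\|x^*\|\le1/(2\Lambda)$. By the Hahn–Banach theorem, the continuous map
$$(r_n)_n:\Omega\cap B_{X^*}\to\{-1,1\}^{\mathbb N}$$
is onto. Radon probability measures lift through continuous surjections of compact Hausdorff spaces. So there is a Radon probability $\mu$ on $\Omega\cap B_{X^*}$ under which the $r_n$ are independent with means $x^*(e_n)\in[-\frac12,\frac12]$. In particular $\mu\in\mathcal M$.

The functional $y^*=x^*-\beta(\mu)$ vanishes on every $e_n$ and has norm at most 2. Translating $\mu$ by $y^*$ gives a measure on $\Omega$ with the same joint law of $(r_n)$ and with barycentre $x^*$. Hence $x^*\in B$.

It follows that $B$ is the dual ball of an equivalent norm $|\cdot|$ on $X$.

**Changing one bias.** Let $x^*=\beta(\mu)$ with $\mu\in\mathcal M$. Put $m_n=\mathbb E_\mu(r_n\mid\Sigma_{n-1})$, taking $m_n=0$ on null atoms. Then $|m_n|\le\frac12$. Define
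$$\varphi_n=\frac{1+r_n/2}{1+m_nr_n}.$$
This function is $\Sigma_n$-measurable, and $0<\varphi_n\le3$. Given $\Sigma_{n-1}$, the sign $r_n$ equals $\pm1$ with probability $(1\pm m_n)/2$. Hence
$$\mathbb E_\mu(\varphi_n\mid\Sigma_{n-1})=1,\qquad\mathbb E_\mu(\varphi_nr_n\mid\Sigma_{n-1})=\tfrac12.\tag{5.3}$$

The probability measure $\varphi_n\mu$ belongs to $\mathcal M$. Indeed, (5.3) gives condition (5.1) for indices up to $n$. For indices $l>n$, the density $\varphi_n$ is constant on each atom of $\Sigma_{l-1}$, so (5.1) is inherited from $\mu$. Thus $x_n^*=\beta(\varphi_n\mu)$ lies in $B$, and $x_n^*(e_n)=\frac12$.

By (5.3), the sequence $(\varphi_n-1)$ is bounded and orthogonal in $L_2(\mu)$, so it is weakly null. The map $\varphi\mapsto\int\varphi(\omega)\,\omega\,d\mu(\omega)$, defined by weak-star integration, is a bounded operator from $L_2(\mu)$ to $X^*$. Therefore $x_n^*\to x^*$ in the **weak** topology of $X^*$.

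Put $v_n=2e_n$. By (5.2) and $x_n^*(v_n)=1$, we have $|v_n|=1$. For every $x^{**}\in X^{**}$,
$$\liminf_n|x^{**}+v_n|\ge\lim_n\bigl(x^{**}(x_n^*)+1\bigr)=x^{**}(x^*)+1.$$
Taking the supremum over $x^*\in B$ gives $\liminf_n|x^{**}+v_n|\ge|x^{**}|+1$. The triangle inequality gives the reverse bound.

Thus $X^{**}$ is octahedral, and $X^*$ has the SD2P by the duality of [2]. ∎

## 6. Proof of Theorem C

**The space.** Let $T$ be the tree of finite sequences
$$t=((n_1,\sigma_1),\dots,(n_k,\sigma_k)),\qquad 1\le n_1<\dots<n_k,\quad\sigma_i=\pm1.$$
Put $\ell(t)=n_k$ and $\ell(\emptyset)=0$. Let $E_n$ be the finite-dimensional $\ell_1$-space whose unit vector basis consists of $y_n$ and vectors $u_{n,t}$, one for each $t$ with $\ell(t)<n$. Let $H$ be the algebraic direct sum of the $E_n$, with the $\ell_2$-sum norm.

Define
$$x_\emptyset=0,\qquad x_{t^\frown(n,\sigma)}=x_t+u_{n,t}+\sigma y_n,$$
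and let $K$ be the absolutely convex hull of the $x_t$. All coordinate functionals are bounded by 2 on $K+B_H$, so the gauge of this set is a norm on $H$. Let $Z$ be the completion of $H$ in this norm.

The natural projections $P_n$ onto $E_1+\dots+E_n$ preserve $K$ and $B_H$. Hence $(E_n)$ is a monotone finite-dimensional decomposition of $Z$. The dual norm is
$$\|f\|=\sup_t|f(x_t)|+\|f\|_{H^*},\qquad\|f\|_{H^*}^2=\sum_n\|f|_{E_n}\|_\infty^2.\tag{6.1}$$

**An SSD2P norm.** Let $y_n^*$ be the coordinate functional of $y_n$. Let $B$ be the closure in $Z$ of
$$A=\{w\in K+B_H:|y_n^*(w)|\le1\text{ for all }n\}.$$
Then $\frac12B_Z\subset B\subset B_Z$ and $\|y_n\|_B=1$.

Every $w\in A$ can be written as a finite sum $w=\sum_ta_tx_t+z$ with $z\in B_H$ and $\sum|a_t|=1$. Equality can be arranged because $x_\emptyset=0$. For large $n$, put $d_n=\sum_ta_tu_{n,t}$. Then
$$w+d_n\pm y_n=\sum_{a_t\ne0}a_t\,x_{t^\frown(n,\pm\operatorname{sgn}a_t)}+z\in A.$$
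By (6.1), both $(d_n)$ and $(y_n)$ are weakly null. Given finitely many slices of $B$, apply this to one point of $A$ in each slice and take $n$ large. This shows that $(Z,\|\cdot\|_B)$ has the SSD2P.

**Absence of $c_0$.** Suppose that $Z$ contains $c_0$. A gliding hump argument gives integers $0=b_0<b_1<\cdots$, projections $R_j=P_{b_j}-P_{b_{j-1}}$ and unit vectors $w_j=R_jw_j$ with
$$\Bigl\|\sum_{j\le N}\varepsilon_jw_j\Bigr\|\le M$$
for some $M$, all $N$ and all signs $\varepsilon_j$. Choose $g_j=g_j\circ R_j\in Z^*$ with $g_j(w_j)=1$ and $\|g_j\|\le2$.

Fix $N$, and put $\gamma=1/30$ and $c=\gamma/\sqrt N$. Let $\varepsilon_1,\dots,\varepsilon_N$ be independent symmetric random signs, and let $G=c\sum_{j\le N}\varepsilon_jg_j$. Define a random linear functional $f$ on $H$ by recursion on $n$:
$$f(y_n)=G(y_n),\qquad f(u_{n,t})=\begin{cases}G(u_{n,t}),&|f(x_t)|\le1,\\-\operatorname{sgn}(f(x_t))\,|G(y_n)|,&|f(x_t)|>1.\end{cases}$$
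Then $\|f|_{E_n}\|_\infty\le\|G|_{E_n}\|_\infty\le2c$, and $\|f\|_{H^*}\le\|G\|_{H^*}\le2\gamma$.

Fix $t$, and follow the values $f(x_s)$ as $s$ runs through the initial segments of $t$. Every step has size at most $4c$. A step starting in $[-1,1]$ equals the corresponding step of $G$. A step starting outside $[-1,1]$ is zero or is directed towards that interval. Hence $|f(x_t)|\le1+4c$, and (6.1) gives
$$\|f\|\le4.\tag{6.2}$$

Next consider only the steps whose level $n$ lies in $(b_{j-1},b_j]$, where $j\le N$. Over any run of consecutive such steps, $G$ changes by at most $4c$.

If all these steps start in $[-1,1]$, then $|f(R_jx_t)|\le4c$. Otherwise, $f$ changes by at most $4c$ up to the first value in this stretch that lies outside $[-1,1]$. By symmetry, suppose that value is above 1. All later values in the stretch lie in $[1-8c,1+4c]$. Indeed, each return to $[-1,1]$ lands above $1-4c$, and $f$ then follows $G$ until it exceeds 1 again.

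In both cases $|f(R_jx_t)|\le16c$. Consequently,
$$|(f-G)(R_jx_t)|\le20c.\tag{6.3}$$

Let $\mathcal E_t$ be the event that $|G(x_s)|>1$ for some initial segment $s$ of $t$, including $t$ itself. Outside $\mathcal E_t$, the functionals $f$ and $G$ agree on all these $x_s$. They therefore agree on $R_jx_t$ and on every $u_{n,t}$.

Each such $G(x_s)$ is within $2c\le\frac12$ of a partial sum of $c\sum_j\varepsilon_jg_j(x_t)$. This sum has variance at most $4\gamma^2$. Kolmogorov's maximal inequality gives
$$\mathbb P(\mathcal E_t)\le16\gamma^2.\tag{6.4}$$

Put $\Delta_j=\mathbb E[\varepsilon_j(f-G)]\circ R_j$. By (6.3) and (6.4), $|\Delta_j(x_t)|\le320\gamma^2c$ for every $t$. Moreover,
$$\Delta_j(y_n)=0,\qquad|\Delta_j(u_{n,t})|\le32\gamma^2c\,\|g_j|_{E_n}\|_\infty.$$
By (6.1), $\|\Delta_j\|\le384\gamma^2c\le c/2$. Using (6.2), we obtain
$$4M\ge\mathbb E\,f\Bigl(\sum_{j\le N}\varepsilon_jw_j\Bigr)=\sum_{j\le N}\bigl(c+\Delta_j(w_j)\bigr)\ge\frac{Nc}2=\frac{\sqrt N}{60}.$$
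This is false for large $N$. Hence $Z$ does not contain $c_0$. ∎
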